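\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{{\sf d}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\CD}{{\sf CD}}
\newcommand{\dive}{\mathop{\rm div}\nolimits}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathbf D}
\newcommand{\Harm}{{\rm Harm}}
\newenvironment{proof}{\par\medskip\noindent{\em proof} \rm}{\hfill$\square$\par\medbreak}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{On the Poincar\'e lemma and the first de Rham cohomology of $\RCD(K,N)$ spaces}
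\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper has three aims:
\begin{itemize}
\item[i)] To prove that on every compact $\RCD(K,N)$ space with $N<\infty$, collapsed or not, closed 1-forms are locally exact, also around singular points.
\item[ii)] To deduce that the first de Rham cohomology group defined by Gigli through Sobolev calculus is isomorphic to the first singular cohomology group. Thus the number of independent harmonic 1-forms is the first Betti number.
\item[iii)] To show that the Poincar\'e inequality for 1-forms holds with a uniform constant on every compact family of such spaces on which the essential dimension is constant.
\end{itemize}
The method is to regard a 1-form as a connection on a circle bundle, and to show that closedness gives the total space a lower Ricci bound which does not depend on the size of the form or of the fibers.
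\end{abstract}

\tableofcontents

\section{Introduction}

The calculus built by Gigli in \cite{G15} rests on the duality between differentials and gradients of Sobolev functions and makes no use of charts. On infinitesimally Hilbertian $\CD(K,N)$ spaces, now called $\RCD(K,N)$ spaces, it was carried to second order in \cite{G18}. There one finds differential forms, an exterior differential, a Hodge Laplacian and de Rham cohomology groups $H^k_{\rm dR}(X)$. All these objects are defined up to negligible sets, and one would like to know whether they describe the topology of the space.

On a manifold the link is the Poincar\'e lemma, which is proved by integrating along a smooth contraction of a ball. Here no such contraction is available: there are even Ricci limit spaces in which no open set is a manifold \cite{HNW}. Moreover, the equation $\d\omega=0$ is imposed only almost everywhere, so it does not visibly prevent $\omega$ from having periods on small loops around the singular set. We prove that there are no such periods.

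Let $H^{1,2}_\d$ be the Sobolev space of 1-forms of \cite{G18}, and put
\[
Z^1(X):=\{\omega\in H^{1,2}_\d:\d\omega=0\},\qquad H^1_{\rm dR}(X):=Z^1(X)/\{\d f:f\in W^{1,2}(X)\}.
\]

\begin{theorem}[Poincar\'e lemma and de Rham theorem]\label{thm:main}
Let $(X,\sfd,\mm)$ be a compact $\RCD(K,N)$ space, $N<\infty$.
\begin{itemize}
\item[i)] There is $r_0>0$ such that every $\omega\in Z^1(X)$ is the differential of a Sobolev function on every ball of radius $r_0$.
\item[ii)] Integration along loops induces an isomorphism of $H^1_{\rm dR}(X)$ onto $H^1(X;\R)$. In particular, the space of harmonic 1-forms has dimension $b_1(X)$.
\end{itemize}
\end{theorem}

The argument also applies to forms which are only almost closed, and this gives a quantitative statement.

\begin{theorem}[Uniform Poincar\'e inequality for 1-forms]\label{thm:gap}
Let $\mathcal K$ be a family of compact normalized $\RCD(K,N)$ spaces, $N<\infty$, which is compact for measured Gromov-Hausdorff convergence. Assume that all its members have the same essential dimension. Then there is $C$ such that
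\[
\inf_{\eta\in Z^1(X)}\int|\alpha-\eta|^2\,\d\mm\leq C\int|\d\alpha|^2\,\d\mm,\qquad\forall X\in\mathcal K,\ \forall\alpha\in H^{1,2}_\d(X).
\]
\end{theorem}

The assumption on the dimension cannot be removed, because collapsing Berger spheres have small eigenvalues on 1-forms \cite{CC}. By \cite{DG}, it is satisfied by the non-collapsed spaces with volume at least $v$ and diameter at most $D$, which form a compact family. In particular, on closed $n$-manifolds with ${\rm Ric}\geq K$, volume at least $v$ and diameter at most $D$, the first positive eigenvalue of the Hodge Laplacian on 1-forms is bounded from below in terms of $n,K,v,D$.

\bigskip

Let us recall the closest earlier results. The Hodge theorem, which identifies $H^1_{\rm dR}$ with the harmonic forms, is in \cite{G18}. Gigli and Rigoni \cite{GR} characterized flat tori among $\RCD(0,N)$ spaces by the condition $\dim H^1_{\rm dR}=N$. Mondello, Mondino and Perales \cite{MMP} did the same using a topological Betti number. To our knowledge it was not known whether the two invariants agree. Given Wang's theorem that $\RCD(K,N)$ spaces are semi-locally simply connected \cite{W}, the inequality $b_1\leq\dim H^1_{\rm dR}$ is easy, and the content of Theorem \ref{thm:main} is the opposite one. Honda studied the Hodge Laplacian under convergence in \cite{Ho1}, \cite{Ho2}. Honda and Mondino \cite{HM} proved the uniform Poincar\'e inequality for 1-forms on non-collapsed four-manifolds with two-sided Ricci bounds.

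Our results concern degree one and compact spaces, and `closed' is meant in the sense of \cite{G18} recalled above. We claim nothing about forms of higher degree. Nor do we address $\CD(K,N)$ spaces which are not infinitesimally Hilbertian.

\subsection{The smooth case as a guideline}

Let $(X,g)$ be a closed manifold with ${\rm Ric}\geq K$, $K\leq0$, and let $\omega$ be a 1-form. On $X\times S^1$ consider the connection metric
\[
g+\eps^{-2}(\d\theta-\omega)^2 .
\]
Where $\omega=\d f$, this is a product metric. So if $\omega$ is closed, the Ricci curvature is at least $K$ for every $\eps>0$, and the same is true for every multiple of $\omega$. We will run this reasoning backwards: first we obtain the Ricci bound from $\d\omega=0$ by integration by parts, and then we deduce local exactness from the Ricci bound.

To see why the second step is possible, suppose that a very short loop has period $a\neq0$. Its horizontal lift joins $(x,0)$ to $(x,a)$. Going around the loop $J$ times we find $J$ arcs of the fiber, each of measure $\eps$, within unit distance of $(x,0)$, and they are disjoint when $\eps<|a|$. Hence such loops are excluded if unit balls have measure $O(\eps)$ with respect to ${\rm vol}_g\otimes\d\theta$. This way of counting is modeled on Anderson's argument for short geodesics \cite{An}.

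The volume of balls can be read from the spectrum. On functions of the form $f(x)e^{ik\theta}$ the energy is
\[
\int|\d f+ikf\omega|^2+\eps^2k^2|f|^2 .
\]
The first term is the energy of a magnetic Laplacian, whose relation with the periods of $\omega$ is classical \cite{Sh}. If its bottom eigenvalue is bounded uniformly in $k$, then the bundle has about $1/\eps$ bounded eigenvalues, and the heat kernel estimates give the volume bound.

\subsection{The general situation}

\noindent{\bf Chapter \ref{se:bundle}} We define the bundle through its Dirichlet form and prove a Bochner inequality whose error term involves only $\d\omega$. We call $\omega$ \emph{flat} if all the bundles associated with its multiples are $\RCD(K,N+1)$ spaces. Harmonic forms are flat, and so are limits of almost harmonic forms when the dimension does not drop.

\bigskip

\noindent{\bf Chapter \ref{se:poinc}} We prove that flat forms are locally exact. The uniform bound on the magnetic eigenvalue is obtained by induction on scales at a single regular point of $X$. The doubling property of the bundles then carries the information to all points, the singular ones included.

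\bigskip

\noindent{\bf Chapter \ref{se:appl}} We deduce the two theorems.

\section{Preliminaries}

\subsection{$\RCD$ spaces and Dirichlet forms}

Unless otherwise stated, $(X,\sfd,\mm)$ is a compact $\RCD(K,N)$ space which is not a point, and $\mm$ is a probability measure with full support. There is an integer $n\leq N$, the essential dimension, with the following two properties \cite{MN}, \cite{BS}, \cite{GP}. The tangent module has dimension $n$ almost everywhere. At almost every $x$, the normalized blow-ups of $X$ at $x$ converge to $\R^n$ with a multiple of Lebesgue measure; such points are called regular. Decreasing $K$ and increasing $N$, we assume from now on that
\[
K\leq0,\qquad N>n .
\]

If $|\nabla f|\leq C$ a.e.\ on $B_{4r}(x)$, then $f$ has a $C$-Lipschitz representative on $B_r(x)$. The heat flow $P_t$ and its kernel satisfy, for $t\leq1$,
\begin{equation}\label{eq:kernel}
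p_t(x,x)\leq\frac{C(K,N)}{\mm(B_{\sqrt t}(x))},\qquad\qquad|\nabla P_tf|^2\leq\frac{C(K)}t\,P_t(|f|^2),
\end{equation}
see \cite{JLZ}, \cite{AGS}. Together with the Bishop-Gromov inequality, this gives, for $2\leq p\leq q\leq\infty$ and $t\leq 1$,
\begin{equation}\label{eq:pq}
\|P_tf\|_{L^q}+\||\nabla P_tf|\|_{L^q}\leq Ct^{-\frac12-\frac N2(\frac1p-\frac1q)}\|f\|_{L^p},
\end{equation}
where $C$ depends only on $K$, $N$ and an upper bound $D$ for the diameter.

\begin{lemma}\label{le:lip}
Let $f\in D(\Delta)$ be complex valued with $|\Delta f|\leq A(|f|+|\nabla f|)$. Then $\|f\|_{L^\infty}+\||\nabla f|\|_{L^\infty}\leq C(K,N,D,A)\|f\|_{L^2}$.
\end{lemma}
\begin{proof}
From $\int|\nabla f|^2\leq\int|f||\Delta f|$ we get $\|f\|_{W^{1,2}}\leq C\|f\|_{L^2}$. Write $f=P_1f-\int_0^1P_t\Delta f\,\d t$. By \eqref{eq:pq}, an $L^p$ bound on $|f|+|\nabla f|$ gives an $L^q$ bound whenever $\frac1p-\frac1q<\frac1N$. We reach $q=\infty$ in finitely many steps.
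\end{proof}

We will recognize $\RCD$ spaces by the following result, which combines \cite{AGS} with \cite{EKS}, \cite{AMS} and \cite{CM}.

\begin{theorem}[Bochner implies $\RCD$]\label{thm:be}
Let $M$ be a compact metrizable space and $\mu$ a finite Borel measure with full support. Let $\E$ be a strongly local symmetric Dirichlet form on $L^2(\mu)$ with $\E(1)=0$, carr\'e du champ $\Gamma$ and generator $L$. Assume that its intrinsic distance $\sfd_\E$ induces the topology of $M$ and that functions with $\Gamma(F)\leq1$ have continuous representatives. Assume also that
\begin{equation}\label{eq:be}
\int\tfrac12\Gamma(F)L\varphi-\varphi\,\Gamma(F,LF)\,\d\mu\geq\int\varphi\Big(K\Gamma(F)+\frac{(LF)^2}{N'}\Big)\d\mu
\end{equation}
for all $F\in D(L)$ with $LF\in D(\E)$, and all non-negative $\varphi\in D(L)$ with $\varphi,L\varphi\in L^\infty$. Then $(M,\sfd_\E,\mu)$ is an $\RCD(K,N')$ space, its Sobolev space is $D(\E)$, and $|\nabla F|^2=\Gamma(F)$.
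\end{theorem}

\subsection{Differential forms}

We identify 1-forms with vector fields and use the calculus of \cite{G18}. The space $H^{1,2}_\d$ is the closure of the test forms under $\|\alpha\|_{L^2}+\|\d\alpha\|_{L^2}$. The space $H^{1,2}_{\rm H}$ is their closure when $\|\dive\alpha\|_{L^2}$ is added to the norm. We need the following facts.

\begin{itemize}
\item Each $\alpha\in H^{1,2}_{\rm H}$ has a covariant derivative $\nabla\alpha(u,w)=\nabla_u\alpha\cdot w$, and
\begin{equation}\label{eq:gaffney}
\d\alpha(u,w)=\nabla\alpha(u,w)-\nabla\alpha(w,u),\qquad\int|\nabla\alpha|^2\leq\int|\d\alpha|^2+(\dive\alpha)^2-K|\alpha|^2 .
\end{equation}
If $\alpha,\beta\in H^{1,2}_{\rm H}$ are bounded, then $\alpha\cdot\beta\in W^{1,2}$ and $u\cdot\nabla(\alpha\cdot\beta)=\nabla\alpha(u,\beta)+\nabla\beta(u,\alpha)$.
\item $\nabla f\in Z^1(X)$ for $f\in W^{1,2}$, and $\nabla f\in H^{1,2}_{\rm H}$ for $f\in D(\Delta)$. Multiplication by a Lipschitz function preserves $H^{1,2}_\d$ and $H^{1,2}_{\rm H}$, with the usual Leibniz rules.
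\item The Hodge heat flow $H_t$ is the semigroup of the form $\int|\d\alpha|^2+(\dive\alpha)^2$ on $H^{1,2}_{\rm H}$. It preserves divergence-free fields and satisfies
\begin{equation}\label{eq:dom}
|H_t\alpha|^2\leq e^{-2Kt}P_t(|\alpha|^2).
\end{equation}
\end{itemize}

For a 2-tensor $T$ write $\tr(T^2)=\sum_{a,b}T_{ab}T_{ba}$, in an orthonormal frame. Put
\[
{\sf r}(\varphi,\alpha):=\varphi\big((\dive\alpha)^2-\tr((\nabla\alpha)^2)\big)+(\alpha\cdot\nabla\varphi)\dive\alpha-\nabla\alpha(\alpha,\nabla\varphi).
\]
For a test function $\varphi$, the number $\int{\sf r}(\varphi,\alpha)\,\d\mm$ is the integral of $\varphi$ against the Ricci measure ${\bf Ric}(\alpha,\alpha)$ of \cite{G18}. Han's dimensional lower bound on this measure \cite{Han} reads
\begin{equation}\label{eq:han}
\int{\sf r}(\varphi,\alpha)\,\d\mm\geq\int\varphi\Big(K|\alpha|^2+\frac{(\dive\alpha-\tr\nabla\alpha)^2}{N-n}\Big)\d\mm,\qquad\alpha\in H^{1,2}_{\rm H},\ \varphi\geq0 .
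\end{equation}
If $\alpha$ is bounded, \eqref{eq:han} extends to all non-negative $\varphi\in W^{1,2}\cap L^\infty$, by approximating $\varphi$ with $P_t\varphi$.

Let $\Harm(X):=\{\omega\in H^{1,2}_{\rm H}:\d\omega=0,\ \dive\omega=0\}$. The next lemma contains the Hodge theorem of \cite{G18} in degree one.

\begin{lemma}\label{le:hodge}
If $\alpha\in H^{1,2}_\d$ and $\dive\alpha=0$, then $\alpha\in H^{1,2}_{\rm H}$. We have the orthogonal decomposition $Z^1(X)=\Harm(X)\oplus\{\nabla f:f\in W^{1,2}\}$, and harmonic forms are bounded.
\end{lemma}
\begin{proof}
By the Poincar\'e inequality, gradients form a closed subspace of $L^2$. Let $\alpha_j$ be test forms converging to $\alpha$ in $H^{1,2}_\d$, and solve $\Delta f_j=\dive\alpha_j$. Then $\alpha_j-\nabla f_j\in H^{1,2}_{\rm H}$ is the orthogonal projection of $\alpha_j$ onto divergence-free fields, and it has the same differential as $\alpha_j$. Hence it converges to $\alpha$ in $H^{1,2}_{\rm H}$. The decomposition follows. A harmonic form is fixed by $H_1$, so it is bounded by \eqref{eq:dom} and \eqref{eq:kernel}.
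\end{proof}

\begin{lemma}\label{le:closed}
If a form $\eta$ is locally the gradient of a Lipschitz function, then $\eta\in Z^1(X)$.
\end{lemma}
\begin{proof}
Take a finite Lipschitz partition of unity $(\rho_a)$ and Lipschitz functions $f_a$ on $X$ with $\eta=\nabla f_a$ near the support of $\rho_a$. Then $\eta=\sum\rho_a\nabla f_a\in H^{1,2}_\d$, and $\d\eta=\sum\nabla\rho_a\wedge\nabla f_a=\nabla(\sum\rho_a)\wedge\eta=0$.
\end{proof}

\subsection{Convergence}\label{se:conv}

The class of pointed normalized $\RCD(K,N)$ spaces is compact for pointed measured Gromov-Hausdorff convergence. Along a convergent sequence, strong and weak $L^2$ convergence of functions are defined in \cite{GMS}. Strong $W^{1,2}$ convergence means strong $L^2$ convergence together with convergence of the energies. The following facts, for functions supported in balls of a fixed radius about the base points, are taken from \cite{GMS}, \cite{AH1}, \cite{AH2}.

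\begin{itemize}
\item[(C1)] A sequence bounded in $W^{1,2}$ has a subsequence which converges strongly in $L^2$, and the energy is lower semicontinuous.
\item[(C2)] Every Sobolev function on the limit is a strong $W^{1,2}$ limit. If it is Lipschitz, the approximating functions can be taken equi-Lipschitz and supported in any given neighborhood of its support.
\item[(C3)] If equi-Lipschitz functions $f_j,g_j$ converge strongly in $W^{1,2}$ to $f,g$, then $\nabla f_j\cdot\nabla g_j\to\nabla f\cdot\nabla g$ strongly in $L^2$.
\item[(C4)] If $f_j\to f$ strongly in $L^2$, then $P_tf_j\to P_tf$ strongly in $W^{1,2}$. If moreover $\Delta f_j$ is bounded in $L^2$, then $f_j\to f$ strongly in $W^{1,2}$.
\end{itemize}

\section{Circle bundles}\label{se:bundle}

\subsection{Definition and basic properties}

Let $S^1=\R/2\pi\Z$, $M=X\times S^1$ and $\mu=\mm\otimes\d\theta$. For a function $F$ on $M$, we denote by $\nabla F$ its gradient in the $X$ variable and by $F'$ its derivative in $\theta$. Given a bounded divergence-free field $\omega$ on $X$ and $\eps>0$, put
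\[
DF:=\nabla F+F'\omega,\qquad\Gamma(F):=|DF|^2+\eps^2(F')^2,\qquad\E(F):=\int\Gamma(F)\,\d\mu ,
\]
on the Sobolev space of the product $X\times S^1$. The quantity $\Gamma(F)$ is comparable to $|\nabla F|^2+(F')^2$. So $\E$ is a strongly local Dirichlet form, its intrinsic distance is bi-Lipschitz equivalent to the product distance, and functions with bounded $\Gamma$ have Lipschitz representatives. Thus all the assumptions of Theorem \ref{thm:be} hold, except possibly \eqref{eq:be}. We call the resulting metric measure space $M_{\omega,\eps}$.

The generator $L$ preserves Fourier modes. On functions $f(x)e^{ik\theta}$, $k\in\Z$, it acts as
\[
f\ \mapsto\ \Delta f+2ik\,\omega\cdot\nabla f-k^2(|\omega|^2+\eps^2)f,\qquad f\in D(\Delta),
\]
and this operator has compact resolvent. Let $\mathcal V$ be the space of real functions which are finite linear combinations of eigenfunctions $f(x)e^{ik\theta}$. By Lemma \ref{le:lip}, elements of $\mathcal V$ are trigonometric polynomials in $\theta$ whose coefficients are Lipschitz and have bounded Laplacian. By spectral truncation, it is enough to check \eqref{eq:be} for $F\in\mathcal V$.

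\begin{definition}[Flat forms]
A bounded divergence-free field $\omega$ is flat if, for every $\lambda\in\R$ and $\eps>0$, the Dirichlet form of $M_{\lambda\omega,\eps}$ satisfies \eqref{eq:be} with $N'=N+1$.
\end{definition}

Multiples of flat forms are flat by definition.

\begin{lemma}[Geometry of the bundle]\label{le:geo}
Let $\omega$ be flat. Then $M_{\omega,\eps}$ is an $\RCD(K,N+1)$ space, and its distance $\sfd_M$ has the following properties.
\begin{itemize}
\item[i)] The rotations $R_a(x,\theta)=(x,\theta+a)$ are measure preserving isometries, and $\sfd_M(z,R_az)\leq|a|/\eps$.
\item[ii)] The projection onto $X$ is a submetry: $\min_{\vartheta}\sfd_M((x,\theta),(y,\vartheta))=\sfd(x,y)$.
\item[iii)] The projection onto $S^1$ is Lipschitz with constant $(\|\omega\|_{L^\infty}^2+\eps^2)^{1/2}$.
\end{itemize}
\end{lemma}
\begin{proof}
The first assertion is Theorem \ref{thm:be}. Rotations preserve $\Gamma$, and $\Gamma(F)\leq1$ implies $|F'|\leq1/\eps$; this proves $(i)$. For functions independent of $\theta$ we have $\Gamma(F)=|\nabla F|^2$. Applying this to $\sfd(x,\cdot)$ gives $\geq$ in $(ii)$. Applying it to the $\sfd_M$-distance from the fiber over $x$, which is invariant under rotations, gives $\leq$. For functions of $\theta$ alone we have $\Gamma(F)=(|\omega|^2+\eps^2)(F')^2$, which gives $(iii)$.
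\end{proof}

\subsection{The Bochner inequality}

\begin{proposition}[Bochner inequality with error]\label{prop:boch}
Let $\omega\in H^{1,2}_{\rm H}$ be bounded and divergence-free. Let $F\in\mathcal V$, and let $\varphi\in D(L)\cap L^\infty$ be non-negative. Then \eqref{eq:be} holds with $N'=N+1$ after subtracting
\begin{equation}\label{eq:error}
C\big(\|\varphi\|_{L^\infty}+\E(\varphi)^{1/2}\big)\big(\|\d\omega\|_{L^2}+\|\d\omega\|^2_{L^2}\big)
\end{equation}
from its right hand side. Here $C$ depends only on the suprema of $|F'|$, $|DF|$ and $|DF'|$.
\end{proposition}
\begin{proof}
We work with sections of $TX\oplus\R$. Put $\psi:=(\omega,\eps)$ and $\D G:=(\nabla G,0)+G'\psi$, so that $\Gamma(G,H)=\D G\cdot\D H$. Let
\[
\alpha:=DF,\qquad\beta:=\alpha'=DF',\qquad Z:=\D F=(\alpha,\eps F'),\qquad y:=\psi\cdot Z .
\]
The fields $\alpha,\beta$ are trigonometric polynomials in $\theta$ with bounded coefficients in $H^{1,2}_{\rm H}$. The functions $y$ and $\Gamma(F)$ are trigonometric polynomials with coefficients in $W^{1,2}\cap L^\infty$. This justifies the computations below. From $\Gamma(G,F)=\alpha\cdot\nabla G+yG'$ we get
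\[
LF=\dive\alpha+y' .
\]

\noindent{\bf Step 1: the Hessian.} For sections $U,W$ of $TX\oplus\R$, with $u$ the first component of $U$, define
\[
S(U,W):=\nabla_uZ\cdot W+(\psi\cdot U)(Z'\cdot W).
\]
Then $\frac12\D\Gamma(F)\cdot U=S(U,Z)$, and
\begin{equation}\label{eq:traces}
\tr S=\tr\nabla\alpha+y',\qquad\qquad\tr(S^2)=\tr((\nabla\alpha)^2)+2\,\psi\cdot\nabla_\beta Z+(y')^2 .
\end{equation}
The two mixed blocks of $S$ both equal $\eps\beta$. Also, $\d\alpha=\beta\wedge\omega+F'\d\omega$. Hence, if $w$ is the first component of $W$,
\begin{equation}\label{eq:antisym}
S(U,W)-S(W,U)=F'\,\d\omega(u,w).
\end{equation}
Integrating by parts, the left hand side of \eqref{eq:be} becomes
\begin{equation}\label{eq:lhs}
\int-S(Z,\D\varphi)+LF\,\D\varphi\cdot Z+\varphi(LF)^2\,\d\mu-\int F'\,\d\omega(D\varphi,\alpha)\,\d\mu .
\end{equation}

\noindent{\bf Step 2: a cancellation.} We have $\D\varphi\cdot Z=\alpha\cdot\nabla\varphi+y\varphi'$ and
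\[
S(Z,\D\varphi)=\nabla\alpha(\alpha,\nabla\varphi)+y\,\beta\cdot\nabla\varphi+\varphi'(\psi\cdot\nabla_\alpha Z+yy').
\]
Together with \eqref{eq:traces}, this shows that the first integrand in \eqref{eq:lhs} equals
\[
{\sf r}(\varphi,\alpha)+\varphi\tr(S^2)+T_1+T_2+T_3,
\]
where
\[
T_1=2\varphi(y'\dive\alpha-\psi\cdot\nabla_\beta Z),\qquad T_2=(y'\alpha-y\beta)\cdot\nabla\varphi,\qquad T_3=\varphi'(y\dive\alpha-\psi\cdot\nabla_\alpha Z).
\]
Now use $\psi\cdot\nabla_uZ=u\cdot\nabla y-\nabla\omega(u,\alpha)$. Integrating $T_2$ by parts in $X$ and $T_3$ by parts in $\theta$, we get
\[
\begin{split}
\int T_1&=\int\varphi\big(2y'\dive\alpha-2\beta\cdot\nabla y+2\nabla\omega(\beta,\alpha)\big),\\
\int T_2&=\int\varphi\big(-y'\dive\alpha-\alpha\cdot\nabla y'+y\dive\beta+\beta\cdot\nabla y\big),\\
\int T_3&=\int\varphi\big(-y'\dive\alpha+\alpha\cdot\nabla y'-y\dive\beta+\beta\cdot\nabla y-\nabla\omega(\beta,\alpha)-\nabla\omega(\alpha,\beta)\big).
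\end{split}
\]
The sum is $\int\varphi\,\d\omega(\beta,\alpha)\,\d\mu$.

\medskip

\noindent{\bf Step 3: conclusion.} The tensor $S$ acts on a space of dimension $n+1$. By \eqref{eq:antisym},
\[
\tr(S^2)\geq\frac{(\tr S)^2}{n+1}-(F')^2|\d\omega|^2 .
\]
Apply \eqref{eq:han} for a.e.\ $\theta$, and note that $\dive\alpha-\tr\nabla\alpha=LF-\tr S$. Since $K\leq0$, we have $K|\alpha|^2\geq K\Gamma(F)$. Moreover
\[
\frac{(\tr S)^2}{n+1}+\frac{(LF-\tr S)^2}{N-n}\geq\frac{(LF)^2}{N+1}.
\]
This gives \eqref{eq:be} up to the three terms containing $\d\omega$, and these are bounded by \eqref{eq:error}.
\end{proof}

\begin{corollary}\label{cor:flat}
Harmonic forms are flat.
\end{corollary}

\subsection{Stability}

Proposition \ref{prop:stab} is needed only for Theorem \ref{thm:gap}. Its first step is a version of the Rellich theorem for forms in \cite{Ho1}, \cite{Ho2}.

\begin{proposition}[Limits of almost harmonic forms]\label{prop:stab}
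Let $X_j\to X$ be compact normalized $\RCD(K,N)$ spaces converging in the measured Gromov-Hausdorff sense. Assume that all of them, including $X$, have essential dimension $n$. Let $\omega_j\in H^{1,2}_{\rm H}(X_j)$ be divergence-free and uniformly bounded, with $\|\d\omega_j\|_{L^2}\to0$. Then there is a flat form $\omega$ on $X$ such that, along a subsequence:
\begin{itemize}
\item[i)] $|\omega_j|^2\to|\omega|^2$ strongly in $L^2$;
\item[ii)] $\omega_j\cdot\nabla f_j\to\omega\cdot\nabla f$ weakly in $L^2$ whenever $(f_j)$ is bounded in $W^{1,2}$ and $f_j\to f$ in $L^2$. The convergence is strong if $f_j\to f$ strongly in $W^{1,2}$.
\end{itemize}
\end{proposition}
\begin{proof}
{\bf Step 1: the limit.} Choose a countable dense family $(u^a)$ in $W^{1,2}(X)$ consisting of heat flows of bounded functions. By (C4), each $u^a$ is a strong $W^{1,2}$ limit of equi-Lipschitz functions $u^a_j$ with Laplacians bounded in $L^2$. By \eqref{eq:gaffney}, the functions $h^a_j:=\omega_j\cdot\nabla u^a_j$ and $|\omega_j|^2$ are bounded in $W^{1,2}\cap L^\infty$. Along a subsequence they converge strongly in $L^2$, say to $h^a$ and $w$.

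By (C3), $|\sum c_ah^a|\leq C|\nabla\sum c_au^a|$ a.e.\ for all finite sums. So there is a bounded field $\omega$ with $\omega\cdot\nabla u^a=h^a$ for all $a$. The strong convergence in $(ii)$ follows by density, and it implies $\dive\omega=0$. The weak convergence then follows from the identity
\[
\int g_j\,\omega_j\cdot\nabla f_j=-\int f_j\,\omega_j\cdot\nabla g_j,
\]
where $g_j$ approximates a Lipschitz function as in (C2).

Now fix $n$ indices. Let $G_j$ be the Gram matrix of the corresponding gradients $\nabla u^a_j$, and $h_j$ the vector of the corresponding $h^a_j$. Since the tangent module of $X_j$ has dimension $n$,
\[
|\omega_j|^2\det G_j=h_j\cdot{\rm adj}(G_j)\,h_j\qquad\text{a.e.},
\]
and the same identity holds on $X$. In the limit we get $(w-|\omega|^2)\det G=0$. As the indices vary, the sets $\{\det G>0\}$ cover almost all of $X$. This proves $(i)$.

\medskip

\noindent{\bf Step 2: flatness.} Replacing $\omega_j$ by $\lambda\omega_j$, it is enough to consider $M_{\omega,\eps}$. On the $k$-th Fourier mode the energy of $M_{\omega_j,\eps}$ is, up to the factor $2\pi$,
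\[
\int|\nabla f|^2+2k\,{\rm Im}(\bar f\,\omega_j\cdot\nabla f)+k^2(|\omega_j|^2+\eps^2)|f|^2\,\d\mm_j .
\]
By $(i)$ and $(ii)$, the last two terms are continuous along sequences which are bounded in $W^{1,2}$ and converge in $L^2$. By (C1) and (C2), these forms therefore converge in the sense of Mosco, and sequences of bounded norm and energy are precompact. Hence semigroups, eigenvalues and spectral projections converge \cite{KS}.

So every $F\in\mathcal V$ is a limit of functions $F_j\in\mathcal V_j$ involving a bounded range of modes and eigenvalues, with $L_jF_j\to LF$. By Lemma \ref{le:lip} and (C4), the coefficients of $F_j$ and $L_jF_j$ are equi-Lipschitz and converge strongly in $W^{1,2}$. By (C3), $(i)$ and $(ii)$, the functions $\Gamma_j(F_j)$, $\Gamma_j(F_j,L_jF_j)$ and $(L_jF_j)^2$ converge in $L^2$ to the corresponding functions on $M$.

Let $\varphi\in D(L)$ be bounded and non-negative, and approximate it in $L^2$ by uniformly bounded non-negative functions $\varphi_j$. Apply Proposition \ref{prop:boch} to $F_j$ and $e^{tL_j}\varphi_j$. For fixed $t>0$ the error \eqref{eq:error} tends to zero. We obtain \eqref{eq:be} for $F$ and $e^{tL}\varphi$, and we conclude by letting $t\downarrow0$.
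\end{proof}

\section{Flat forms are locally exact}\label{se:poinc}

\subsection{The bottom of the magnetic spectrum}

\begin{proposition}\label{prop:ground}
There is $\Lambda_X<\infty$ with the following property. For every flat $\omega$ there is a non-zero $f\in W^{1,2}(X;\C)$ such that
\[
\int|\nabla f+if\omega|^2\,\d\mm\leq\Lambda_X\int|f|^2\,\d\mm .
\]
\end{proposition}

The point is that $\Lambda_X$ does not depend on the size of $\omega$.

\begin{proof}
Fix a regular point $x\in X$. For $r\in(0,1]$ let
\[
\kappa(\omega,r):=\inf\Big\{r^2\,\frac{\int|\nabla f+if\omega|^2\,\d\mm}{\int|f|^2\,\d\mm}\ :\ f\in W^{1,2}(X;\C)\setminus\{0\},\ f=0\text{ a.e.\ outside }\bar B_r(x)\Big\}.
\]
Clearly $\kappa(\omega,r)\leq4\kappa(\omega,r/2)$. Testing with $(1-\sfd(x,\cdot)/r)^+$ gives
\[
\kappa(\omega,r)\leq C_0+r^2\|\omega\|^2_{L^\infty},
\]
where $C_0$ depends only on the doubling constant. Fix a non-zero real function $\chi\in C^\infty_c(B_{1/2}(0))$ on $\R^n$, and a number
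\[
\Lambda>\max\Big\{C_0,\ \frac{\int|\nabla\chi|^2}{\int\chi^2}\Big\}.
\]
We claim that there is $r_1\in(0,1]$ such that, for all flat $\omega$ and all $r\leq r_1$,
\begin{equation}\label{eq:claim}
\kappa(\omega,r)\leq4\Lambda\qquad\Rightarrow\qquad\kappa(\omega,r)\leq\Lambda .
\end{equation}
This is enough. Indeed, for a given $\omega$ we have $\kappa(\omega,2^{-j}r_1)\leq\Lambda$ for $j$ large. By \eqref{eq:claim} and downward induction on $j$ we get $\kappa(\omega,r_1)\leq\Lambda$, and we can take $\Lambda_X=2\Lambda/r_1^2$.

Suppose that the claim fails. Then there are flat forms $\omega_j$ and radii $r_j\to0$ with $\Lambda<\kappa(\omega_j,r_j)\leq4\Lambda$.

\medskip

\noindent{\bf Step 1: blow-up.} Let $M_j$ be the space $M_{\omega_j,1/r_j}$ with the distance divided by $r_j$, the measure $\mu_j:=\mu/(2\pi\mm(B_{r_j}(x)))$ and the base point $(x,0)$. Its carr\'e du champ is
\[
\Gamma_j(F)=r_j^2|\nabla F+F'\omega_j|^2+(F')^2 .
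\]
By Lemma \ref{le:geo}, $M_j$ is an $\RCD(r_j^2K,N+1)$ space. It projects by a submetry $p_j$ onto $(X,\sfd/r_j)$, the fibers have diameter at most $\pi$, and $\mu_j(p_j^{-1}(B_{r_j}(x)))=1$.

Along a subsequence, $M_j$ converges to an $\RCD(0,N+1)$ space $Y$. The rotations converge to an action $R_a$ of $S^1$ on $Y$ by measure preserving isometries. The maps $p_j$ converge to an invariant submetry $p:Y\to\R^n$ with bounded fibers.

A coordinate line of $\R^n$ lifts to a line in $Y$. The corresponding component of $p$ is 1-Lipschitz and has slope one along the lift, so up to a constant it lies between the two Busemann functions of the lift. By the splitting theorem \cite{G13}, it is the projection onto a factor $\R$. Repeating this $n$ times we get
\[
Y=\R^n\times Q
\]
as metric measure spaces, where $Q$ is compact and $p$ is the first projection. The isometries $R_a$ preserve $p$, so they act on the factor $Q$ alone.

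\medskip

\noindent{\bf Step 2: the first Fourier mode survives.} Choose $f_j$ almost optimal for $\kappa(\omega_j,r_j)$, and normalize $F_j:=f_je^{i\theta}$ in $L^2(\mu_j)$. These functions have uniformly bounded supports and energies. By (C1), a subsequence converges strongly in $L^2$ to a function $F\neq0$, and $F\circ R_a=e^{ia}F$.

Pick $\zeta\in C_c(\R^n)$ and a Lipschitz function $h$ on $Q$ such that $F$ is not orthogonal to $\zeta h$. Put
\[
g:=\frac1{2\pi}\int_0^{2\pi}e^{-ia}\,h\circ R_a\,\d a .
\]
Then $\langle F,\zeta g\rangle=\langle F,\zeta h\rangle\neq0$. So $g$ is a non-zero Lipschitz function on $Q$ with $g\circ R_a=e^{ia}g$.

\medskip

\noindent{\bf Step 3: a better competitor.} By (C2), the function $G:=\chi g$ is a strong $W^{1,2}$ limit of equi-Lipschitz functions $G_j$ supported in $U_j:=p_j^{-1}(B_{r_j}(x))$. Projection onto the first Fourier mode preserves the $L^2$ limit, the condition on the support and the Lipschitz bound, and it does not increase the energy. By lower semicontinuity we may thus assume that $G_j=g_j(x)e^{i\theta}$.

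Let $u^1,\dots,u^n\in C^\infty_c(\R^n)$ agree with the coordinates on $B_2(0)$. In the same way, projecting onto the zeroth mode, we approximate $u^a\circ p$ strongly in $W^{1,2}$ by equi-Lipschitz functions $u^a_j$ which do not depend on $\theta$. By (C3),
\[
\int_{U_j}\big|r_j^2\,\nabla u^a_j\cdot\nabla u^b_j-\delta_{ab}\big|^2\,\d\mu_j\to0,\qquad\qquad\Gamma_j(G_j,u^a_j)\to g\,\partial_a\chi\quad\text{strongly in }L^2 .
\]
The horizontal gradient $DG_j=(\nabla g_j+ig_j\omega_j)e^{i\theta}$ lies in the complexified tangent module of $X$, which has dimension $n$. Also, $\Gamma_j(G_j,u^a_j)=r_j^2DG_j\cdot\nabla u^a_j$. Fix $\delta\in(0,1)$. Wherever the Gram matrix of the $n$ fields $r_j\nabla u^a_j$ is at least $(1-\delta){\rm Id}$, these fields form a basis, and
\[
(1-\delta)\,r_j^2|DG_j|^2\leq\sum_a|\Gamma_j(G_j,u^a_j)|^2 .
\]
The rest of $U_j$ has measure tending to zero, and $r_j|DG_j|$ is uniformly bounded. Letting $j\to\infty$ and then $\delta\downarrow0$, we find
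\[
\limsup_{j\to\infty}\kappa(\omega_j,r_j)\leq\limsup_{j\to\infty}\frac{\int r_j^2|DG_j|^2\,\d\mu_j}{\int|G_j|^2\,\d\mu_j}\leq\frac{\int_Y|\nabla\chi|^2|g|^2}{\int_Y\chi^2|g|^2}=\frac{\int|\nabla\chi|^2}{\int\chi^2}<\Lambda .
\]
This is a contradiction, and \eqref{eq:claim} is proved.
\end{proof}

\subsection{Volume of balls and construction of the primitive}

\begin{theorem}\label{thm:exact}
There is $r_0>0$ such that every flat form on $X$ is the gradient of a Lipschitz function on every ball of radius $r_0$.
\end{theorem}
\begin{proof}
Let $\omega$ be flat. Multiplying it by a constant, we assume $|\omega|\leq1$. We work in $M_{\omega,\eps}$ with $\eps\in(0,1)$. The constants below depend on $X$ only.

\medskip

\noindent{\bf Step 1: balls have measure $O(\eps)$.} For each $k\in\Z$ the form $k\omega$ is flat. By Proposition \ref{prop:ground}, $-L$ has an eigenvalue not larger than $\Lambda_X+\eps^2k^2$ in the $k$-th Fourier mode. There are at least $1/\eps$ integers with $|k|\leq1/\eps$. Hence the heat kernel $q_t$ of $M_{\omega,\eps}$ satisfies
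\[
\int q_1(z,z)\,\d\mu(z)={\rm Trace}(e^{L})\geq\frac{e^{-\Lambda_X-1}}\eps .
\]
Apply the first bound in \eqref{eq:kernel} to the $\RCD(K,N+1)$ space $M_{\omega,\eps}$. Since $\mu(M)=2\pi$, we find a point $z_0$ with $\mu(B_1(z_0))\leq C\eps$. By Lemma \ref{le:geo}, every point is within distance ${\rm diam}(X)$ of some $R_az_0$. The Bishop-Gromov inequality then gives
\begin{equation}\label{eq:vol}
\mu(\bar B_2(z))\leq C\eps,\qquad\forall z\in M .
\end{equation}

\noindent{\bf Step 2: no shortcuts in the fibers.} For $x\in X$ put
\[
A_x(r):=\{a\in S^1:\sfd_M((x,0),(x,a))\leq r\}.
\]
Since rotations are isometries, $A_x(r)+A_x(s)\subset A_x(r+s)$. Identifying $S^1$ with $(-\pi,\pi]$, Lemma \ref{le:geo} gives, for $r\leq1$,
\[
[-\eps r,\eps r]\subset A_x(r)\subset[-2r,2r].
\]
By the submetry property, for each $y\in B_1(x)$ the ball $\bar B_2((x,0))$ contains a rotated copy of $A_x(1)$ in the fiber over $y$. The measures $\mm(B_1(x))$ are bounded from below. So \eqref{eq:vol} yields $|A_x(1)|\leq C_1\eps$ for all $x$.

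Fix an integer $J>C_1$ and let $\rho:=1/(2J)$. We claim that
\begin{equation}\label{eq:noloop}
A_x(\rho)\subset[-\eps,\eps],\qquad\forall x\in X .
\end{equation}
Suppose that $a\in A_x(\rho)$ and $|a|>\eps$. Since $J|a|\leq1$, the intervals $la+[-\frac\eps2,\frac\eps2]$, $l=1,\dots,J$, lie in $(-\pi,\pi)$, and they are disjoint. They are contained in $A_x(J\rho+\frac12)=A_x(1)$. Their total length is $J\eps>C_1\eps$, which is impossible.

\medskip

\noindent{\bf Step 3: the primitive.} Fix $x\in X$ and let
\[
G:=\big(\tfrac\rho2-\sfd_M((x,0),\cdot)\big)^+ ,
\]
so that $|DG|\leq1$, and $DG=0$ a.e.\ on $\{G=0\}$. For $y\in B_{\rho/4}(x)$ consider the set $I_y:=\{\theta:G(y,\theta)>0\}\subset(-\rho,\rho)$. The difference of two points of $I_y$ belongs to $A_y(\rho)$, so $I_y$ has diameter at most $\eps$ by \eqref{eq:noloop}. By Lemma \ref{le:geo}, $G(y,\cdot)\geq\rho/4$ at some point, hence $G(y,\cdot)\geq\rho/8$ on an interval of length $\eps\rho/4$. Thus
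\[
\int G(y,\theta)\,\d\theta\geq\frac{\eps\rho^2}{32}.
\]
On $B_{\rho/4}(x)$ define the Lipschitz function
\[
f_\eps(y):=\frac{\int\theta\,G(y,\theta)\,\d\theta}{\int G(y,\theta)\,\d\theta}.
\]
It satisfies $|f_\eps|\leq\rho$, and $|\theta-f_\eps(y)|\leq\eps$ for $\theta\in I_y$. Substituting $\nabla G=DG-G'\omega$ and integrating by parts in $\theta$, we get
\[
\nabla\!\int G\,\d\theta=\int DG\,\d\theta,\qquad\qquad\nabla\!\int\theta\,G\,\d\theta=\int\theta\,DG\,\d\theta+\omega\int G\,\d\theta .
\]
Therefore
\[
|\nabla f_\eps-\omega|=\frac{\big|\int(\theta-f_\eps)DG\,\d\theta\big|}{\int G\,\d\theta}\leq\frac{32\,\eps}{\rho^2}\qquad\text{a.e.\ on }B_{\rho/4}(x).
\]
Let $r_0:=\rho/16$. The functions $f_\eps$ are bounded and equi-Lipschitz on $B_{r_0}(x)$. Along a sequence $\eps\downarrow0$ they converge uniformly there to a Lipschitz function $f$, and $\nabla f=\omega$.
\end{proof}

\begin{remark}[The role of the dimension bound]{\rm
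The Poincar\'e lemma fails for $N=\infty$. The product of countably many circles with square summable lengths is a compact $\RCD(0,\infty)$ space. Let $s_l$ be arclength on the $l$-th circle. The form $\sum_l2^{-l}\d s_l$ is harmonic. It is exact on no ball, because each ball contains a cylinder set in which all but finitely many coordinates are free.
}\end{remark}

\section{Cohomology and spectral gap}\label{se:appl}

\subsection{Proof of the de Rham theorem}

By Lemma \ref{le:hodge}, every closed form is the sum of a harmonic form and a gradient. Harmonic forms are flat by Corollary \ref{cor:flat}. So part $(i)$ of Theorem \ref{thm:main} follows from Theorem \ref{thm:exact}.

For part $(ii)$, identify $H^1_{\rm dR}(X)$ with $\Harm(X)$. A harmonic form has Lipschitz primitives on small balls, and two such primitives differ by a locally constant function on the intersection of their domains. By continuing a primitive along a path we define the integral of the form on any continuous path. This integral is invariant under homotopies with fixed endpoints. We obtain a linear map
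\[
{\rm Per}:\Harm(X)\to{\rm Hom}(\pi_1(X),\R)=H^1(X;\R).
\]

If ${\rm Per}(\omega)=0$, then $\omega$ has a global Lipschitz primitive. Since $\dive\omega=0$, it follows that $\omega=0$. So ${\rm Per}$ is injective.

To prove surjectivity, let $\sigma\in{\rm Hom}(\pi_1(X),\R)$. By \cite{W}, $X$ is semi-locally simply connected. So it has a simply connected cover $\tilde X$, which we endow with the lifted length distance, and $\pi_1(X)$ acts on it by deck transformations. Choose a compactly supported Lipschitz function $\xi$ on $\tilde X$ with $\sum_\gamma\xi(\gamma^{-1}y)=1$ for all $y$, and put
\[
f(y):=\sum_{\gamma\in\pi_1(X)}\sigma(\gamma)\,\xi(\gamma^{-1}y).
\]
Then $f(\gamma y)=f(y)+\sigma(\gamma)$. The local branches of $f$ therefore define a bounded form $\eta$ on $X$ with periods $\sigma$, and $\eta\in Z^1(X)$ by Lemma \ref{le:closed}. Write $\eta=\omega+\nabla u$ with $\omega$ harmonic. The gradient of $u$ is bounded, so $u$ is Lipschitz, and ${\rm Per}(\omega)=\sigma$. \hfill$\square$

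\subsection{Proof of the uniform Poincar\'e inequality}

Suppose that Theorem \ref{thm:gap} fails. The space $Z^1$ is closed in $L^2$, so we can subtract orthogonal projections onto it. We find spaces $X_j\in\mathcal K$, converging to some $X\in\mathcal K$, and forms $\alpha_j\in H^{1,2}_\d(X_j)$ with
\[
\alpha_j\perp Z^1(X_j),\qquad\|\alpha_j\|_{L^2}=1,\qquad\|\d\alpha_j\|_{L^2}\to0 .
\]
In particular $\dive\alpha_j=0$, so $\alpha_j\in H^{1,2}_{\rm H}$ by Lemma \ref{le:hodge}.

Put $\omega_j:=H_1\alpha_j$. These fields are divergence-free, and they are uniformly bounded by \eqref{eq:dom} and \eqref{eq:kernel}. By the spectral theorem, both $\|\d\omega_j\|_{L^2}$ and $\|\omega_j-\alpha_j\|_{L^2}$ are at most $\|\d\alpha_j\|_{L^2}$. Proposition \ref{prop:stab} gives, along a subsequence, a flat limit $\omega$ on $X$ with $\int|\omega|^2\,\d\mm=1$. We will transfer its periods back to $X_j$.

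Let $r_0$ be given by Theorem \ref{thm:exact} for the space $X$. Choose a finite $\frac{r_0}{20}$-dense set $\{x_a\}\subset X$ and Lipschitz primitives $f_a$ of $\omega$ on $B_{r_0}(x_a)$. Write $a\sim b$ if $\sfd(x_a,x_b)\leq r_0/4$. In this case $f_a-f_b$ is a constant $c_{ab}$ on the connected set $B_{3r_0/4}(x_a)$. If $a,a',b$ are pairwise related, evaluation at $x_a$ gives
\begin{equation}\label{eq:cocycle}
c_{ab}-c_{a'b}=c_{aa'} .
\end{equation}

Choose points $x^j_a\in X_j$ converging to $x_a$, and let $U^j_a:=B_{r_0/10}(x^j_a)$. For $j$ large these balls cover $X_j$, and $U^j_a$ meets $U^j_b$ only if $a\sim b$. Normalizing the functions $(\frac{r_0}{10}-\sfd(x^j_a,\cdot))^+$, we obtain equi-Lipschitz partitions of unity $(\rho^j_a)$. They converge uniformly to the analogous partition $(\rho_a)$ on $X$. Put
\[
h^j_a:=\sum_{b\sim a}c_{ab}\rho^j_b,\qquad\qquad\eta_j:=\sum_a\rho^j_a\nabla h^j_a .
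\]
By \eqref{eq:cocycle}, $h^j_a-h^j_{a'}=c_{aa'}$ on $U^j_a\cap U^j_{a'}$. So $\eta_j=\nabla h^j_a$ on $U^j_a$, and $\eta_j\in Z^1(X_j)$ by Lemma \ref{le:closed}. The forms $\eta_j$ are uniformly bounded. Since $\alpha_j\perp\eta_j$ and $\|\omega_j-\alpha_j\|_{L^2}\to0$, we have
\[
\int\omega_j\cdot\eta_j\,\d\mm_j\to0 .
\]

On the other hand, carry out the same construction on $X$. It gives $h_a=f_a-u$ on $B_{r_0/10}(x_a)$, where $u:=\sum_b\rho_bf_b$ is Lipschitz on $X$. Hence the resulting form is $\eta=\omega-\nabla u$. By part $(ii)$ of Proposition \ref{prop:stab} and since $\dive\omega=0$,
\[
\int\omega_j\cdot\eta_j\,\d\mm_j=\sum_{a\sim b}c_{ab}\int\rho^j_a\,\omega_j\cdot\nabla\rho^j_b\,\d\mm_j\ \longrightarrow\ \int\omega\cdot(\omega-\nabla u)\,\d\mm=1 .
\]
This contradiction completes the proof. \hfill$\square$

\end{document}
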